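\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\fo}{\mathfrak o}\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}\newcommand{\fJ}{\mathfrak J}
\newcommand{\fM}{\mathfrak M}\newcommand{\fm}{\mathfrak m}
\newcommand{\bA}{\mathbf A}\newcommand{\bC}{\mathbf C}\newcommand{\bQ}{\mathbf Q}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}\newcommand{\ve}{\varepsilon}
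\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\n}{N}

\title{Generalised quadratic forms in four or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood formula for generalised quadratic forms
$Q(X_1,\dots,X_n)+R(X_1^\tau,\dots,X_m^\tau)$ over a Galois number field, with $Q$ non-singular, for all $n\geq5$ and all $m\leq n$, provided only that the singular series converges absolutely. This is a case of a theorem about arbitrary, possibly singular, systems of quadrics. We also treat $n=4$ under a separability condition, without which the formula can fail.
\end{abstract}

\maketitle
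\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The circle method counts the zeros of a non-singular quadratic form over a number field as soon as there are five variables, whatever the degree of the field \cite{Sk}. We show that the same is true for a much wider class of equations.

Let $K\subset\CC$ be a Galois extension of $\QQ$ of degree $d\geq2$, with ring of integers $\fo$. Following Browning, Pierce and Schindler \cite{BPS}, a \emph{generalised quadratic form} $F(X_1,\dots,X_n)$ is a quadratic form over $\fo$ in the $X_i$ and their Galois conjugates. A $\ZZ$-basis of $\fo$ turns the equation $F(x)=N$ into a system $\bQ(x)=N$, where $\bQ=(Q_1,\dots,Q_r)$ consists of $r=d$ integral quadratic forms in $s=dn$ variables. We call $\bQ$ the \emph{descended system}. For a smooth compactly supported function $W$ on $\RR^s$, we study
$$
N_W(F,N;P)=\sum_{x\in\ZZ^s,\ \bQ(x)=N}W(x/P)
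$$
as $P\to\infty$. Put
$$
S_q(a)=q^{-s}\sum_{x\bmod q}e(a\cdot\bQ(x)/q),\qquad I(\beta)=\int_{\RR^s}W(x)e(\beta\cdot\bQ(x))\d x.
$$
The singular series and the singular integral are
$$
\fS(N)=\sum_{q\geq1}\sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}S_q(a)e(-a\cdot N/q),\qquad
\fJ(t)=\int_{\RR^r}I(\beta)e(-\beta\cdot t)\d\beta.
$$
Absolute convergence of $\fS(N)$ will mean that $\sum_q\sum_a|S_q(a)|<\infty$.

\subsection{Five or more variables}
The main results of \cite{BPS} concern the forms
\begin{equation}\label{eq:F}
F=Q(X_1,\dots,X_n)+R(X_1^\tau,\dots,X_m^\tau),
\end{equation}
where $Q,R$ are quadratic forms over $\fo$, $m\leq n$ and $1\neq\tau\in\Gal(K/\QQ)$. Let $\bA$ and $\mathbf B$ be the $n\times n$ matrices of $Q$ and $R$, and put
$$
\sigma=\tau^{-1},\qquad \bC=\sigma(\mathbf B),\qquad D(t)=\det(\bA+t\bC).
$$
For totally real $K$ and $N=0$, an asymptotic formula is proved in \cite[Thm.~1.4]{BPS} when
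$$
n>3m+4-4m/d,
$$
under three assumptions:
\begin{itemize}
\item[(A1)] $Q$ and $R$ are non-singular, and the descended system has codimension $d$;
\item[(A2)] $\rank(\rho(\bA)+t\rho(\bC))\geq n-1$ for all $t\in\RR$ and $\rho\in\Gal(K/\QQ)$;
\item[(A3)] $\deg D\geq m-1$.
\end{itemize}

Kim and Yeon \cite{KY} have recently treated all smooth complete intersections of $r$ quadrics in $s>4r$ variables, improving on the condition $s\geq9r$ of Rydin Myerson \cite{RM}. This gives $n\geq5$ whenever the descended system is smooth. However, for $n\geq3$ the descended system of \eqref{eq:F} is singular as soon as $d\geq3$ (see \S\ref{s:special}). Rydin Myerson allows singularities, but needs every non-zero real combination of the forms to have rank above $8d$. For totally real $K$ this forces $n+m>8d$.

Let $\nu\geq2$ be the order of $\tau$, let $K_0$ be its fixed field, and put
$$
\mu=\min_{\beta\in K^*}\rank(\beta\bA+\sigma(\beta)\bC).
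$$
By Hilbert's Theorem 90, $\mu$ is the least rank of $\bA+t\bC$ for $t\in K$ with $\n_{K/K_0}(t)=1$.

\begin{theorem}\label{t:five}
Let $F$ be given by \eqref{eq:F}, with $\det\bA\neq0$. Assume that $n\geq5$ and $\nu\mu\geq5$. Then the singular series and singular integral converge absolutely, and for any $\Delta<1/10$ we have
$$
N_W(F,N;P)=\fS(N)\fJ(N/P^2)P^{(n-2)d}+O(P^{(n-2)d-\Delta}),
$$
uniformly in $N\in\fo$.
\end{theorem}

For fixed $N$ one may replace $\fJ(N/P^2)$ by $\fJ(0)$. Here and below, $\fS(N)\fJ(0)>0$ if $W\geq0$ is positive at a non-singular real zero of $\bQ$, and $\bQ(x)=N$ has a non-singular solution over every $\ZZ_p$.

For $n\geq5$, the condition $\nu\mu\geq5$ holds in each of the following cases:
\begin{itemize}
\item $K$ is totally real and (A2) holds;
\item $n\geq m+3$, since $\mu\geq n-m$;
\item $\nu\geq5$ and $Q_1,\dots,Q_d$ are linearly independent.
\end{itemize}
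Thus \cite[Thm.~1.4]{BPS} holds for all $n\geq5$, whatever $m$ and $d$ may be, and (A3) is not needed. Theorem \ref{t:five} also contains \cite[Thms.~1.3 and 1.5]{BPS}. Neither of its numerical conditions can be relaxed.

\begin{theorem}\label{t:sharp}
Consider forms \eqref{eq:F} with $\det\bA\neq0$, and weights $W\geq0$.
\begin{enumerate}
\item[(i)] If $\nu\mu\leq4$, then the singular series does not converge absolutely.
\item[(ii)] Let $K=\QQ(\sqrt2)$. For each $n\geq5$ there is a form with $m=n-2$ and $\nu\mu=4$ such that $N_W(F,0;P)\gg P^{2n-4}\log P$ whenever $W(0)>0$.
\item[(iii)] Let $K=\QQ(\sqrt2)$. There is a form with $m=n=\mu=4$ satisfying \textup{(A1)--(A3)}, and a non-singular rational zero $\xi$, such that $N_W(F,0;P)\gg P^4\log P$ whenever $W(\xi)>0$.
\end{enumerate}
\end{theorem}

\subsection{Four variables}
When $n=4$, square-root cancellation on the minor arcs only gives a bound of the same size as the main term. The formula nevertheless holds for generic $Q$ and $R$.

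\begin{theorem}\label{t:four}
Let $F$ be given by \eqref{eq:F}, with $n=4$ and $\det\bA\neq0$, and fix $N\in\fo$. Assume that $D(t)$ is non-constant and square-free, and that it has no root $t\in K$ with $\n_{K/K_0}(t)=1$. If $\nu=2$ and $N=0$, assume also that $D$ has a complex root whose reciprocal is not a root of $\sigma(D)$. Then the singular series and singular integral converge absolutely, and
$$
N_W(F,N;P)=\fS(N)\fJ(0)P^{2d}+o(P^{2d}).
$$
\end{theorem}

For example, this applies to $X_1^2+X_2^2-X_3^2-X_4^2+\sum_{i\leq m}(i+1)(X_i^\tau)^2$, for any $K$ and $\tau$ and any $1\leq m\leq4$. In the example behind Theorem \ref{t:sharp}(iii), the polynomial $D$ is a square. The form $2X_1X_2+(X_1^\tau)^2+2X_3X_4$ has constant $D$, and its subspace $X_1=X_3=0$ contributes as much as the expected main term. We obtain no power saving for $n=4$, and no asymptotic formula for $n\leq3$.

\subsection{Arbitrary generalised quadratic forms}
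Now let $\bQ$ be any system of $r$ integral quadratic forms in $s$ variables, and write $N_W(\bQ,N;P)$ for its counting function. Write $Q_i(x)=\frac12x^tM_ix$ with $M_i$ symmetric, and put $M(\beta)=\sum\beta_iM_i$.

\begin{definition}
Call a triple of subspaces $0\neq U\subset\RR^r$ and $\cA,\cB\subset\RR^s$ \emph{null} if $b^tM(\beta)a=0$ for all $(\beta,a,b)\in U\times\cA\times\cB$. We put
$$
\kappa=\min\frac{\codim\cA+\codim\cB}{\dim U},
$$
the minimum being over all null triples.
\end{definition}

For fixed $U$, the least value of the numerator is the non-commutative rank of $M(U)$; see \cite{FR}. It is at least the rank of any matrix in $M(U)$. Clearly $\kappa\leq s/r$.

\begin{theorem}\label{t:general}
Assume that $\kappa>4$. Then the singular series and singular integral converge absolutely, and for any $\Delta<\frac12-\frac2\kappa$ we have
$$
N_W(\bQ,N;P)=\fS(N)\fJ(N/P^2)P^{s-2r}+O(P^{s-2r-\Delta}),
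$$
uniformly in $N\in\ZZ^r$.
\end{theorem}

Let $\Sigma\subset\CC^s$ be the cone of zeros of $\bQ$ at which the Jacobian matrix has rank less than $r$. Call $\bQ$ \emph{semistable} if $0$ is not in the closure of the $\mathrm{SL}_s(\CC)$-orbit of $M_1\wedge\dots\wedge M_r$.

\begin{corollary}\label{c:general}
We have $\kappa>4$, so that Theorem \ref{t:general} applies, in each of these cases:
\begin{enumerate}
\item[(i)] $s-\dim\Sigma>4r$;
\item[(ii)] $s>4r$ and $\bQ$ is semistable;
\item[(iii)] every non-zero rational combination of $Q_1,\dots,Q_r$ has rank greater than $4r$.
\end{enumerate}
\end{corollary}

Part (i) with $\Sigma=\{0\}$ is the smoothly weighted theorem of Kim and Yeon. Part (ii) covers every generalised quadratic form in $n\geq5$ variables with a semistable descended system. In part (iii), the work of Dietmann \cite{Di} and Schindler \cite{Sc} requires rank greater than $2r(r+1)$.

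\subsection{Remarks on the proof}
We do not use the $\delta$-method of \cite{BPS}. Instead we bound the exponential sum by the height of a lattice, and estimate moments of the height by the method of Eskin, Margulis and Mozes \cite{EMM}. This route was taken for a single form in \cite{BGHM}, and for smooth systems by Kim and Yeon \cite{KY}. The overall plan of \S\ref{s:circle} and \S\ref{s:five} is theirs. The new ingredient is Lemma \ref{l:local}, which replaces their use of smoothness by a lower bound for a Jacobian in terms of $\kappa$. A similar use of Jacobians and B\'ezout's theorem occurs in work of Gressman \cite{Gr}.

For $n=4$ we follow the scheme of \cite{EMM}, combining uniform integrability with Ratner's theorem. The required saving comes from counting algebraic points near a linear subspace (Lemma \ref{l:count}).

In \S\ref{s:descended} we estimate $\kappa$ and prove Theorem \ref{t:sharp}. Facts about lattices are collected in \S\ref{s:lattices}, and \S\ref{s:circle} sets up the circle method. Theorems \ref{t:five} and \ref{t:general} are proved in \S\ref{s:five}, and Theorem \ref{t:four} in \S\ref{s:four}. Implied constants may depend on the field, the forms, $W$, $\Delta$ and $\ve$.

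\section{The rank of the descended system}\label{s:descended}

\subsection{The forms \eqref{eq:F}}\label{s:special}
Use the dual basis to identify $\QQ^d$ with $K$. Then
\begin{equation}\label{eq:trace}
\beta\cdot\bQ(x)=\Tr_{K/\QQ}(\beta F(x))=\Tr_{K/\QQ}\bigl(x^t(\beta\bA+\sigma(\beta)\bC)x\bigr).
\end{equation}
Over $\CC$ we may take the conjugates $\beta_\rho$ and $x_\rho$, for $\rho\in\Gal(K/\QQ)$, as coordinates. The matrix of $\beta\cdot\bQ$ becomes block diagonal, with blocks
\begin{equation}\label{eq:blocks}
\beta_\rho\,\rho(\bA)+\beta_{\rho\sigma}\,\rho(\bC).
\end{equation}
If $n\geq3$, there is therefore a non-trivial complex zero of $\bQ$ supported on a single block. The Jacobian matrix has rank at most $2$ there, so this zero is singular when $d\geq3$.

\begin{lemma}\label{l:kappa}
If $\det\bA\neq0$, then $\kappa=\min(n,\nu\mu)$.
\end{lemma}

\begin{proof}
Let $\beta$ attain $\mu$. The forms in $U=\beta K_0\otimes\RR$ have a common kernel of codimension $d\mu$, and $\dim U=d/\nu$. Hence $\kappa\leq\min(n,\nu\mu)$.

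Conversely, let $U\subset\CC^d$ be a subspace, and let $n_\rho$ be the largest rank of \eqref{eq:blocks} for $\beta\in U$. A generic member of $U$ has rank $\sum n_\rho$. For a coset $\mathcal C$ of $\langle\sigma\rangle$, let $U_{\mathcal C}$ be the projection of $U$ to the coordinates in $\mathcal C$. As $\dim U\leq\sum_{\mathcal C}\dim U_{\mathcal C}$, it suffices to show that
$$
\sum_{\rho\in\mathcal C}n_\rho\geq\min(n,\nu\mu)\dim U_{\mathcal C}.
$$
The determinant of \eqref{eq:blocks} is a non-zero constant times a product of forms $\beta_\rho+\lambda\beta_{\rho\sigma}$. So if $n_\rho<n$, then $\beta_\rho$ is a constant multiple of $\beta_{\rho\sigma}$ on $U$. If some $\rho\in\mathcal C$ has $n_\rho=n$, it follows that $\dim U_{\mathcal C}\leq\#\{\rho\in\mathcal C:n_\rho=n\}$, which is enough.

Otherwise $U_{\mathcal C}$ is zero, or is spanned by a vector $\beta$ with no zero coordinate. In the latter case we may assume that $\sum_{\mathcal C}n_\rho<n$. The number $t_\rho=\beta_{\rho\sigma}/\beta_\rho$ is a root of $\rho(D)$. If $\tilde\rho$ is any extension of $\rho$ to $\overline\QQ$, then $\bA+\tilde\rho^{-1}(t_\rho)\bC$ has rank $n_\rho$. For distinct $\rho,\rho'\in\mathcal C$ the kernels of these matrices meet non-trivially, since $n_\rho+n_{\rho'}<n$. As $\bA$ is invertible, $t=\tilde\rho^{-1}(t_\rho)$ therefore depends neither on $\rho$ nor on the extension. Hence $t\in K$, and $\prod_{\mathcal C}t_\rho=1$ shows that $\n_{K/K_0}(t)=1$. Thus $n_\rho\geq\mu$ for all $\rho\in\mathcal C$.
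\end{proof}

\subsection{Proof of Corollary \ref{c:general}}
Take a null triple attaining $\kappa$, and put $u=\dim U$ and $h=\codim\cA+\codim\cB$. By symmetry of the matrices we may replace $(\cA,\cB)$ by $(\cA\cap\cB,\cA+\cB)$, and so assume that $\cA\subset\cB$.

For (i), fix $0\neq\beta\in U$. The kernel of $M(\beta)$ on $\cA\otimes\CC$ has dimension at least $\dim\cA-\codim\cB=s-h$, and the forms in $U$ vanish on it. Imposing the other $r-u$ equations leaves a subset of $\Sigma$. With $s'=s-\dim\Sigma>4r$, we obtain $h\geq s'-r+u\geq s'u/r>4u$.

For (ii), let $g\in\mathrm{GL}_s$ act by $M\mapsto gMg^t$, and put $\omega=M_1\wedge\dots\wedge M_r$. Choose a basis $e_j$ adapted to $\cA\subset\cB$. Put $w_j=0$ if $e_j\in\cA$, $w_j=1$ if $e_j\in\cB\setminus\cA$, and $w_j=2$ otherwise. Define $\lambda(z)$ by $\lambda(z)^te_j=z^{w_j}e_j$. Then
\begin{equation}\label{eq:1ps}
\det\lambda(z)=z^h,\qquad \lambda(z)\omega=O(|z|^{2u})\quad(z\to0).
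\end{equation}
The element $z^{-h/s}\lambda(z)\in\mathrm{SL}_s$ sends $\omega$ to $O(|z|^{2u-2rh/s})$. Hence semistability gives $h/u\geq s/r$.

For (iii) we use Kempf's theorem \cite[Thm.~4.2, Cor.~4.3]{Ke}, in the manner of Derksen \cite{De}; see also Dietmann and Wooley \cite{DW}. Let $\mathrm{GL}_s$ act on an affine variety over $\QQ$. The theorem says that if the orbit closure of a rational point meets a closed invariant $\QQ$-subvariety, then the point tends to that subvariety along a one-parameter subgroup defined over $\QQ$.

Let $\varrho>4r$ be the least rank of a non-zero rational combination, and suppose that $h/u<\varrho/r$. Consider the point $(\omega^{\otimes\varrho},I_s)$, for the action $g(v,X)=((\det g)^{-2r}gv,gX)$. By \eqref{eq:1ps}, its orbit closure meets $\{v=0\}$. Hence there are a rational basis and weights $w_j\geq0$ such that $\lambda(z)\omega$ vanishes to order greater than $2r\sum w_j/\varrho$.

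Order the matrix positions $(i,j)$ by increasing $w_i+w_j$, and choose a rational basis of the span of the $M_i$ in echelon form. Each basis matrix has $\varrho$ non-zero entries in distinct rows and columns. Its leading position therefore has $w_i+w_j\leq2\sum w_j/\varrho$. The Pl\"ucker coordinate of $\omega$ at the $r$ leading positions is non-zero and has weight at most $2r\sum w_j/\varrho$. This is a contradiction, so $\kappa\geq\varrho/r$. \qed

\subsection{Proof of Theorem \ref{t:sharp}}
For (i), let $\beta\in K^*$ attain $\mu$. Put $\beta_\rho=\rho(\beta)$ for $\rho\in\langle\sigma\rangle$, and $\beta_\rho=0$ otherwise. This gives a non-zero $K$-linear combination of the $Q_i$ of rank $\nu\mu\leq4$. For each large prime $p$ that splits completely in $K$, we obtain $a\not\equiv0\bmod p$ with $M(a)$ of rank at most $4$ modulo $p$. Each of the $p-1$ non-zero multiples of $a$ has $|S_p(a)|\geq p^{-2}$, and $\sum1/p$ diverges over these primes.

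For (ii), let $Q_0=2X_1X_2+X_3^2+\dots+X_{n-2}^2$ and $F=Q_0(X)+Q_0(X^\tau)+2X_{n-1}X_n$. Write $x_i=u_i+v_i\sqrt2$, take $u_i,v_i$ even for $i\geq3$, and let $B$ be a small constant times $P$. The equation $F=0$ becomes
$$
u_{n-1}v_n+u_nv_{n-1}=0,\qquad u_1u_2+2v_1v_2=c,
$$
where $c$ is an integer depending on the variables with $i\geq3$. There are $\gg B^{2n-6}\log B$ choices of these variables in $[-B,B]$ satisfying the first equation. There are $\gg B^2$ pairs $u_1,v_1\in[B,2B]$ with $\gcd(u_1,2v_1)=1$. For each choice, the second equation has a solution with $u_2,v_2=O(B)$.

For (iii), write $(X_1+iX_2)(X_3+iX_4)=u+iv$, and put $Q=2(u+\sqrt2v)$ and $R=-Q$. Then $D(t)=((1-t)^2+2(1+t)^2)^2$ has degree $4$ and no real root. We have $F(x)=0$ if and only if $u(x),v(x)\in\QQ$. Write $x_1+ix_2=a+b\sqrt2$ and $x_3+ix_4=a'+b'\sqrt2$, with $a,b,a',b'\in\ZZ[i]$. The equation becomes $ab'+a'b=0$, so (A1)--(A3) hold. Take $\xi=(1,1,1,-1)$ in these coordinates, and consider the solutions
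$$
(a,b,a',b')=(zw_1,\,zw_2,\,z'w_1,\,-z'w_2),
$$
with $w_1,w_2\in\ZZ[i]$ coprime. Each arises at most four times. Let $Y\in[P^{1/4},P^{1/2}]$ be a power of $2$. There are $\gg Y^4$ such pairs with $w_1/Y,w_2/Y$ close to $1$, and $\gg(P/Y)^4$ pairs with $zY/P,z'Y/P$ close to $1$. Summing over $Y$ completes the proof. \qed

\section{Background from the geometry of numbers}\label{s:lattices}

The \emph{height} of a lattice $\Lambda$ in a Euclidean space is
$$
\hgt(\Lambda)=\max_{\Gamma\subset\Lambda}(\det\Gamma)^{-1},
$$
over sublattices of all ranks, with $\det\{0\}=1$. If $\lambda_j$ are the successive minima, Minkowski's second theorem gives $\hgt(\Lambda)\asymp\prod\max(1,1/\lambda_j)$. Hence $\Lambda$ has $O(Y^{\rank\Lambda}\hgt(\Lambda))$ points of length at most $Y$, for $Y\geq1$. The height changes by a bounded factor under a bounded change of norm, or on passing to a sublattice of bounded index. If $V$ is spanned by a sublattice and $\pi$ is the projection to $V^\perp$, then $\det\Gamma=\det(\Gamma\cap V)\det(\pi\Gamma)$, whence
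\begin{equation}\label{eq:exact}
\hgt(\Lambda)\leq\hgt(\Lambda\cap V)\hgt(\pi\Lambda).
\end{equation}
For primitive sublattices we also have \cite[Lemma 5.6]{EMM}
\begin{equation}\label{eq:submod}
\det(\Gamma\cap\Gamma')\det(\Gamma+\Gamma')\leq\det\Gamma\det\Gamma'.
\end{equation}

Define linear maps of $\RR^s\times\RR^s$ by
$$
g_P(x,y)=(Px,y/P),\qquad u_\alpha(x,y)=(x+M(\alpha)y,y),
$$
so that $g_Pu_\alpha=u_{P^2\alpha}g_P$. The lattice $u_\alpha\ZZ^{2s}$ depends only on $\alpha$ modulo $\ZZ^r$. We put
$$
H_P(\alpha)=\hgt(g_Pu_\alpha\ZZ^{2s}).
$$

\section{Setting up the circle method}\label{s:circle}

We have $N_W(\bQ,N;P)=\int_{[0,1]^r}S(\alpha)e(-\alpha\cdot N)\d\alpha$, where
$$
S(\alpha)=\sum_{x\in\ZZ^s}W(x/P)e(\alpha\cdot\bQ(x)).
$$
For $1\leq Z\leq P$, let $\fM(Z)$ be the set of $\alpha\in\RR^r/\ZZ^r$ such that $|q\alpha-a|\leq ZP^{-2}$, in the maximum norm, for some $q\leq Z$ and $a\in\ZZ^r$ with $\gcd(a,q)=1$. These arcs are disjoint if $Z\leq P/2$. Let $\fm(Z)$ be the complement.

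\subsection{The exponential sum}
The next two lemmas are versions of Weyl's inequality; compare \cite[\S\S2--3]{KY}.

\begin{lemma}\label{l:weyl}
We have $S(\alpha)\ll P^{s/2}H_P(\alpha)^{1/2}$.
\end{lemma}

\begin{proof}
For a Schwartz function $\phi$ put $\phi^\sharp(k,h)=\int\phi(x+h)\overline{\phi(x)}e(k\cdot x)\d x$. Poisson summation gives $|\sum_x\phi(x)|^2=\sum_{\lambda\in\ZZ^{2s}}\phi^\sharp(\lambda)$. For $\phi(x)=P^{-s/2}W(x/P)e(\alpha\cdot\bQ(x))$ we have $|\phi^\sharp(\lambda)|=|W^\sharp(g_Pu_\alpha\lambda)|$. Since $W^\sharp$ decays rapidly, the sum is $O(H_P(\alpha))$.
\end{proof}

\begin{lemma}\label{l:minor}
If $Q_1,\dots,Q_r$ are linearly independent and $\alpha\in\fm(Z)$, then $H_P(\alpha)\ll P^s/Z$.
\end{lemma}

\begin{proof}
Let $\alpha\in[0,1]^r$, and suppose that $\Gamma\subset\ZZ^{2s}$ has $\det(g_Pu_\alpha\Gamma)\leq cZP^{-s}$ for a small constant $c$. Write a basis of $\Gamma$ as the columns of $\binom XY$. We have $\det(u_\alpha\Gamma)\gg1$. The map $g_P$ multiplies every Pl\"ucker coordinate by at least $P^{1-s}$, except for the coordinate $\det Y$ in rank $s$. Hence $\Gamma$ has rank $s$ and $0<|\det Y|\leq cZ$.

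Up to sign, the entries of
$$
(X+M(\alpha)Y)\adj Y=X\adj Y+(\det Y)M(\alpha)
$$
are the Pl\"ucker coordinates of $u_\alpha\Gamma$ that $g_P$ multiplies by $P^{2-s}$. They are therefore at most $cZP^{-2}$. By linear independence, a fixed multiple of each $\alpha_i$ is an integral combination of the entries of $M(\alpha)$. Thus $\alpha\in\fM(Z)$ if $c$ is small enough.
\end{proof}

\subsection{Contribution from the major arcs}

\begin{lemma}\label{l:major}
Let $0<\Delta<1/2$. Assume that for all large $Z$, and $P=Z^2$, we have
\begin{equation}\label{eq:annulus}
\int_{\fM(2Z)\setminus\fM(Z)}H_P(\alpha)^{1/2}\d\alpha\ll P^{s/2-2r}Z^{-\Delta}.
\end{equation}
Then the singular series and singular integral converge absolutely. For $Z\leq P^{1-\ve}$ and all $N$,
$$
\int_{\fM(Z)}S(\alpha)e(-\alpha\cdot N)\d\alpha=P^{s-2r}\bigl(\fS(N)\fJ(N/P^2)+O(Z^{-\Delta})\bigr).
$$
Moreover, $\fJ(N/P^2)=\fJ(0)+O_N(P^{-\Delta})$.
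\end{lemma}

\begin{proof}
Suppose that $q\max(1,|\beta|)\leq P^{1-\ve}$. Split $x$ into classes modulo $q$ and apply Poisson summation. A frequency $k\neq0$ leads to the integral $\int W(x)e(\beta\cdot\bQ(x)-Pk\cdot x/q)\d x$. This is $O_A((P|k|)^{-A})$ for every $A$, by integration by parts. Hence
\begin{equation}\label{eq:poisson}
S(a/q+\beta/P^2)=P^sS_q(a)I(\beta)+O_A(P^{-A}).
\end{equation}
Put
$$
\Xi(Z)=\sum_q\sum_a|S_q(a)|\int_{q\max(1,|\beta|)>Z}|I(\beta)|\d\beta.
$$
Take $P=Z^2$ in \eqref{eq:poisson}. By Lemma \ref{l:weyl} and \eqref{eq:annulus}, the range $Z<q\max(1,|\beta|)\leq2Z$ contributes $O(Z^{-\Delta})$. Summing dyadically gives $\Xi(Z)\ll Z^{-\Delta}$. The term $q=1$ shows that $I$ is integrable, and a weight with $I(0)\neq0$ shows that $\sum\sum|S_q(a)|<\infty$.

The asymptotic formula follows on integrating \eqref{eq:poisson} over $\fM(Z)$. The last claim follows on splitting the integral defining $\fJ$ at $|\beta|=P$.
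\end{proof}

Given absolute convergence, $\fS(N)$ is the product of the $p$-adic densities, and $\fJ$ is the continuous density of the push-forward of $W(x)\d x$ under $\bQ$. The positivity statement in the introduction then follows in the usual way from Hensel's lemma and the implicit function theorem.

\section{Five or more variables: proof of Theorems \ref{t:five} and \ref{t:general}}\label{s:five}

Assume that $\kappa>0$, so that the forms are linearly independent. For a subspace $L\subset\RR^{2s}$, let $\Pi(L)$ be the matrix of the orthogonal projection onto $L$. Let $J(g,L)$ be the factor by which $g$ multiplies volumes in $L$. Thus $J(gg',L)=J(g,g'L)J(g',L)$.

\subsection{A single subspace}
We first show that if $g_2$ contracts $L$ strongly, then $u_\beta$ moves $L$ in many directions.

\begin{lemma}\label{l:step}
Let $0<\eta\leq1/2$ and $L\subset\RR^{2s}$. There is a subspace $\cZ\subset\RR^r$ such that
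$$
2^sJ(g_2,L)\geq(1-\eta)^s2^{\kappa\codim\cZ}
\quad\text{and}\quad
\Bigl\|\frac{\mathrm d}{\mathrm dt}\Pi(u_{t\beta}L)\Big|_{t=0}\Bigr\|\gg\eta|\beta|\quad(\beta\in\cZ).
$$
The implied constant depends only on $\bQ$.
\end{lemma}

\begin{proof}
For subspaces $\cA,\cB\subset\RR^s$, let $\|\beta\|_{\cA,\cB}$ be the maximum of $|b^tM(\beta)a|$ over $a\in\cA$ and $b\in\cB$ of length at most $1$. The kernel of this seminorm has dimension at most $(\codim\cA+\codim\cB)/\kappa$. On a complement $\cZ$ of the kernel we have $\|\beta\|_{\cA,\cB}\gg|\beta|$, and this persists for nearby pairs of subspaces. By compactness of the Grassmannians, every pair therefore admits a subspace $\cZ$ with
\begin{equation}\label{eq:compact}
\kappa\codim\cZ\leq\codim\cA+\codim\cB,\qquad\|\beta\|_{\cA,\cB}\gg|\beta|\quad(\beta\in\cZ),
\end{equation}
with a uniform implied constant.

Choose an orthonormal basis $(x_i,y_i)$, $1\leq i\leq l$, of $L$ that diagonalises the form $|y|^2$. Then the $y_i$ are pairwise orthogonal, and so are the $x_i$. Let $\mathcal I=\{i:|y_i|^2<\eta\}$ and $j=\#\mathcal I$, and note that $j\leq s$. Put
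$$
\cA=\operatorname{span}\{y_i:i\notin\mathcal I\},\qquad\cB=\{x_i:i\in\mathcal I\}^\perp.
$$
Then $\codim\cA+\codim\cB=s-l+2j$. The vectors $g_2(x_i,y_i)$ are orthogonal. They have length at least $2(1-\eta)$ for $i\in\mathcal I$, and at least $1/2$ otherwise. Thus $2^sJ(g_2,L)\geq(1-\eta)^s2^{s-l+2j}$, and the first claim holds with $\cZ$ as in \eqref{eq:compact}.

Let $a\in\cA$ and $b\in\cB$ have length at most $1$. There is a vector $v\in L$ with second component $a$ and $|v|\leq\eta^{-1/2}$. The vector
$$
v'=\Bigl(b,\ -\sum_{i\notin\mathcal I}\frac{b\cdot x_i}{|y_i|^2}\,y_i\Bigr)
$$
is orthogonal to $L$, and $|v'|\leq\eta^{-1/2}$ by Bessel's inequality. Let $\dot\Pi$ be the derivative in the statement. Differentiating $\Pi(u_{t\beta}L)u_{t\beta}v=u_{t\beta}v$ gives $\dot\Pi v=(1-\Pi(L))(M(\beta)a,0)$. Hence $v'\cdot\dot\Pi v=b^tM(\beta)a$. Thus $\|\dot\Pi\|\geq\eta\|\beta\|_{\cA,\cB}$, and the second claim follows from \eqref{eq:compact}.
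\end{proof}

\begin{lemma}\label{l:local}
Let $T=2^k$ with $k\geq2$. Uniformly for all subspaces $L\subset\RR^{2s}$, we have
$$
\int_{[0,1]^r}J(g_Tu_\alpha,L)^{-2/\kappa}\d\alpha\ll k^{2r}T^{2s/\kappa-2r}.
$$
\end{lemma}

\begin{proof}
For $0\leq j<k$ put $L_j(\alpha)=g_{2^j}u_\alpha L$, and consider the map
$$
\Phi(\alpha)=\bigl(\alpha,\Pi(L_0(\alpha)),\dots,\Pi(L_{k-1}(\alpha))\bigr).
$$
Fix $\alpha\in[0,1]^r$. Apply Lemma \ref{l:step} to $L_j(\alpha)$ with $\eta=1/k$, obtaining a subspace $\cZ_j$ of codimension $c_j$, say. Multiplying the volume bounds, and using $J(u_\alpha,L)\gg1$, we get
\begin{equation}\label{eq:vol}
T^sJ(g_Tu_\alpha,L)\gg2^{\kappa\sum c_j}.
\end{equation}

Since $L_j(\alpha+t\beta)=u_{4^jt\beta}L_j(\alpha)$, we have $|\Phi'(\alpha)\beta|\gg k^{-1}4^j|\beta|$ for $\beta\in\cZ_j$. Let $\varsigma_1\geq\dots\geq\varsigma_r\geq1$ be the singular values of $\Phi'(\alpha)$, and put $k_i=\#\{j:\dim\cZ_j\geq i\}$. If $k_i\geq1$, then some $j\geq k_i-1$ has $\dim\cZ_j\geq i$. The min-max principle therefore gives $\varsigma_i\gg k^{-1}4^{k_i}$, and this is trivial if $k_i=0$. As $\sum k_i=rk-\sum c_j$, it follows from \eqref{eq:vol} that
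\begin{equation}\label{eq:jac}
\varsigma_1\cdots\varsigma_r\gg k^{-r}T^{2r}4^{-\sum c_j}\gg k^{-r}T^{2r-2s/\kappa}J(g_Tu_\alpha,L)^{-2/\kappa}.
\end{equation}

By the Cauchy--Binet formula, $\varsigma_1\cdots\varsigma_r$ is at most the sum of the absolute values of the $O(k^r)$ maximal minors of $\Phi'(\alpha)$. Each minor is the Jacobian of a map $[0,1]^r\to[-1,1]^r$ whose components are rational functions of degree $O(1)$ without real poles. By B\'ezout's theorem, any point has $O(1)$ preimages at which this Jacobian is non-zero. By the change of variables formula, the absolute value of each minor has integral $O(1)$. Integrating \eqref{eq:jac} completes the proof.
\end{proof}

\subsection{The mean value estimate}
The passage from subspaces to lattices follows \cite[\S5]{EMM}, with convex weights as in Benoist and Quint \cite{BQ}.

\begin{lemma}\label{l:mean}
For any $\ve>0$ we have $\int_{[0,1]^r}H_P(\alpha)^{2/\kappa}\d\alpha\ll P^{2s/\kappa-2r+\ve}$.
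\end{lemma}

\begin{proof}
Fix $T=2^k$. Choose $B\geq1$ such that $J(g_Tu_\alpha,L)\geq1/B$ for all $L$ and all $\alpha\in[0,1]^r$. For a unimodular lattice $\Lambda\subset\RR^{2s}$ put
$$
\phi(\Gamma)=B^{(\rank\Gamma)^2}/\det\Gamma,\qquad f(\Lambda)=\max_{\Gamma\subset\Lambda}\phi(\Gamma).
$$
Then $f\asymp_T\hgt$. If $\Gamma\neq\Gamma'$ are primitive of the same rank, then \eqref{eq:submod} gives
$$
B^2\phi(\Gamma)\phi(\Gamma')\leq\phi(\Gamma\cap\Gamma')\phi(\Gamma+\Gamma')\leq f(\Lambda)^2.
$$
So in each rank at most one primitive $\Gamma$ has $\phi(\Gamma)>f(\Lambda)/B$. All the others satisfy $\phi(g_Tu_\alpha\Gamma)\leq f(\Lambda)$. Apply Lemma \ref{l:local} to the at most $2s+1$ exceptions, and recall that $2s/\kappa\geq2r$. We obtain
$$
\int_{[0,1]^r}f(g_Tu_\alpha\Lambda)^{2/\kappa}\d\alpha\leq Ck^{2r}T^{2s/\kappa-2r}f(\Lambda)^{2/\kappa},
$$
with $C$ independent of $k$ and $\Lambda$. Choose $k$ so large that $Ck^{2r}\leq T^\ve$.

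Let $m_j=\int_{[0,1]^r}f(g_{T^j}u_\alpha\ZZ^{2s})^{2/\kappa}\d\alpha$. We have $g_Tu_\beta g_{T^j}u_\alpha=g_{T^{j+1}}u_{\alpha+T^{-2j}\beta}$. Integrating over $\alpha$ and $\beta$, and using periodicity in $\alpha$, gives $m_{j+1}\leq T^{2s/\kappa-2r+\ve}m_j$. The lemma follows, since $H_P\asymp_TH_{T^j}$ for $T^j\leq P<T^{j+1}$.
\end{proof}

\subsection{Conclusion}
Suppose that $\kappa>4$. Lemmas \ref{l:minor} and \ref{l:mean} give
$$
\int_{\fm(Z)}H_P^{1/2}\d\alpha\ll(P^s/Z)^{1/2-2/\kappa}\int_{[0,1]^r}H_P^{2/\kappa}\d\alpha\ll P^{s/2-2r+\ve}Z^{-(1/2-2/\kappa)}.
$$
In particular, \eqref{eq:annulus} holds for every $\Delta<\frac12-\frac2\kappa$. Theorem \ref{t:general} follows from Lemmas \ref{l:weyl} and \ref{l:major}, on taking $Z=P^{1-\ve}$. Theorem \ref{t:five} then follows from Lemma \ref{l:kappa}, which gives $\kappa\geq5$.

\section{Four variables: proof of Theorem \ref{t:four}}\label{s:four}

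We now have $r=d$ and $s=4d$, and we assume the hypotheses of Theorem \ref{t:four}.

\subsection{Factorising the height}
Put $\mathbf T=\bA^{-1}\bC$, and choose a composition series of $K^4$ as a $K[\mathbf T]$-module. Its factors, listed with repetition, are number fields $E_i\supset K$ on which $\mathbf T$ acts as an element $\theta_i$. Put $f_i=[E_i:\QQ]$, so that $\sum f_i=4d$. Define $\ell_i:K\to E_i$ by
$$
\ell_i(\alpha)=\alpha+\theta_i\sigma(\alpha),
$$
and extend it $\RR$-linearly. Each $\ell_i$ is injective, since $\ell_i(\alpha)=0$ with $\alpha\in K^*$ would make $\sigma(\alpha)/\alpha$ a root of $D$ of norm $1$.

Let $E=\prod E_i$ and $\ell=(\ell_i)$. The letter $v$ will run over complex embeddings, and we give $E\otimes\RR$ the norm $\max_v|\gamma_v|$. In the coordinates of \eqref{eq:blocks}, the $4d$ linear forms $\ell_v(\beta)$ are the forms $\beta_\rho+\theta\beta_{\rho\sigma}$, with $\theta$ running over the eigenvalues of $\rho(\mathbf T)$. By our hypothesis on $D$, there is a non-zero eigenvalue, and every non-zero eigenvalue is simple. We claim that
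\begin{equation}\label{eq:five}
\#\{v:\ell_v(\beta)\neq0\}\geq5\qquad(0\neq\beta\in\CC^d).
\end{equation}
Indeed, take a coset of $\langle\sigma\rangle$ on which $\beta$ is not identically zero. If no coordinate in it vanishes, each $\rho$ in the coset contributes at least $3$. Otherwise, some $\rho$ has $\beta_\rho\neq0=\beta_{\rho\sigma}$ and contributes $4$, while another has $\beta_\rho=0\neq\beta_{\rho\sigma}$ and contributes at least $1$.

For $\gamma\in E_i$ let $\fq(\gamma)$ be the denominator ideal, and put
$$
Y_i(\alpha,\gamma)=P\Bigl(\n\fq(\gamma)\prod_v\bigl(1+P^2|\ell_v(\alpha)-\gamma_v|\bigr)\Bigr)^{-1/f_i},
$$
the product being over the embeddings of $E_i$. Let $y_i(\alpha)=\max(1,\sup_\gamma Y_i(\alpha,\gamma))$, so that $y_i\leq P$. The supremum is attained if it exceeds $1$. The functions $y_i$ are periodic under the lattice $\cL=\ell^{-1}(\fo_E)$, which is commensurable with $\ZZ^d$. The measure of an $\cL$-periodic set inside $[0,1]^d$ is therefore at most a constant times its density.

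\begin{lemma}\label{l:factor}
We have $H_P(\alpha)\ll\prod_iy_i(\alpha)^{f_i}$.
\end{lemma}

\begin{proof}
By \eqref{eq:trace}, $M(\alpha)$ is a fixed invertible rational matrix times the matrix of $\alpha+\sigma(\alpha)\mathbf T$. After a fixed linear change of variables and passage to a commensurable lattice, \eqref{eq:exact} gives $H_P(\alpha)\ll\prod\hgt(\Lambda_i)$, where
$$
\Lambda_i=\{(P(a+\ell_i(\alpha)b),\,b/P):a,b\in\fo_{E_i}\}.
$$
This is an $\fo_{E_i}$-module of rank $2$ and of fixed covolume. Its successive minima thus satisfy $\lambda_{f_i+1}\gg\lambda_{2f_i}\gg1$, and so $\hgt(\Lambda_i)\ll1+\lambda_1^{-f_i}$. If $\lambda_1$ is small, a shortest vector has $b\neq0$. With $\gamma=-a/b$ we then have
$$
\lambda_1^{f_i}\gg\prod_v\bigl(|b_v|/P+P|a_v+\ell_v(\alpha)b_v|\bigr)\geq Y_i(\alpha,\gamma)^{-f_i}.\qedhere
$$
\end{proof}

The next result is a repulsion estimate, in the spirit of \cite{RM}.

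\begin{lemma}\label{l:level}
Let $y,B\geq1$. Consider the $\alpha$ for which some $\gamma\in E_i$ has $Y_i(\alpha,\gamma)\geq y$ and $1+P^2|\ell_i(\alpha)-\gamma|\geq B$. They form a set of density $O(y^{-2d}B^{-1/4})$.
\end{lemma}

\begin{proof}
Write $f=f_i$. First fix powers of two $B_v\geq1$, and restrict to
$$
B_v\leq1+P^2|\ell_v(\alpha)-\gamma_v|<2B_v.
$$
Then $\n\fq(\gamma)\leq X$, where $X=(P/y)^f/\prod B_v$. Let $\mathcal K$ be the convex body of $\beta\in\RR^d$ with $|\ell_v(\beta)|\leq2B_vP^{-2}$ for all embeddings $v$ of $E_i$. Put $\vartheta=2y^{-2}(\prod B_v)^{-1/f}$, and suppose that $\vartheta<1/4$.

Let $\alpha,\alpha'$ be points of our set in the same translate of $(8\vartheta)^{-1}\mathcal K$, with associated $\gamma,\gamma'$. Then $|\gamma_v-\gamma'_v|<2B_vP^{-2}/\vartheta$ for every $v$, so that $|\n(\gamma-\gamma')|<X^{-2}$. This forces $\gamma=\gamma'$, whence $\alpha-\alpha'\in2\mathcal K$. Our set thus has relative measure at most $(16\vartheta)^d$ in every such translate. Averaging over translates shows that its density is $O(\vartheta^d)$, which is also trivially true if $\vartheta\geq1/4$. Since $d/f\geq1/4$, the lemma follows on summing over the $B_v$ with $\max B_v>B/2$.
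\end{proof}

\subsection{Points near a subspace}
For $\gamma=(\gamma_i)\in E$, put $q(\gamma)=\prod\n\fq(\gamma_i)$, and let $\dist(\gamma)$ be the distance from $\gamma$ to $\ell(\RR^d)$. For $X\geq1$ and $0\leq\delta\leq1$, let $\Omega(X,\delta)$ be the set of $\gamma\in E/\ell(\cL)$ such that
$$
\n\fq(\gamma_i)\leq X^{f_i}\ \text{ for all $i$},\qquad\dist(\gamma)\leq\delta X^{-2}.
$$

\begin{lemma}\label{l:count}
We have $\#\Omega(X,0)\ll X^{11d/6}$ and $\#(\Omega(X,\delta)\setminus\Omega(X,0))\ll\delta^{1/16}X^{2d}$.
\end{lemma}

\begin{proof}
We begin with $\Omega(X,0)$. By \eqref{eq:five}, any $4d-4$ of the forms $\ell_v$ span all linear forms. The same is true modulo any prime of a Galois closure of the $E_i$ that lies above a large rational prime $p$. So if $\alpha\in\QQ^d$ is not $p$-integral, then at least five of the $\ell_v(\alpha)$ have valuation at most that of $1/p$. Hence, for large $p$ and $\gamma\in\Omega(X,0)$, if $p\mid q(\gamma)$ then $p^5\mid q(\gamma)$. Since $q(\gamma)\leq X^{4d}$, there are $O(X^{4d/5+\ve})$ possible tuples of denominator ideals. Distinct points of $\ell(\QQ^d)$ with the same denominators have different first components, and so are at least $1/X$ apart. Each tuple thus occurs $O(X^d)$ times, which proves the first bound.

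Next we show that
\begin{equation}\label{eq:spacing}
\#\Omega(X,1)\ll X^{2d},\qquad\#\{\gamma\in\Omega(X,1):p\mid q(\gamma)\}\ll X^{2d}p^{-1/4},
\end{equation}
for every prime $p$. Choose representatives within $X^{-2}$ of a fixed bounded part of $\ell(\RR^d)$. Taking norms shows that they are at least $X^{-2}$ apart, which gives the first estimate. For the second, fix $i$ and a prime ideal above $p$ dividing $\fq(\gamma_i)$, and note that $p\leq X^{f_i}$. The difference of two such $\gamma_i$ has a denominator of norm at most $X^{2f_i}/p$. So distinct $\gamma_i$ are at least $p^{1/f_i}X^{-2}$ apart, and there are $O(X^{2d}p^{-d/f_i})$ of them. As $\ell_i$ is injective, $\gamma_i$ determines $\gamma$ to within $O(X^{-2})$, leaving $O(1)$ choices. This proves \eqref{eq:spacing}.

We may now assume that $\delta>0$ is small, and we put $z=\delta^{-1/2}$. Call $q$ \emph{good} if
$$
\sum_{p\mid q,\ p>z}p^{-1}\leq z^{-1/8}.
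$$
By \eqref{eq:spacing}, the number of $\gamma\in\Omega(X,1)$ for which $q(\gamma)$ is not good is
$$
\ll z^{1/8}X^{2d}\sum_{p>z}p^{-5/4}\ll\delta^{1/16}X^{2d}.
$$
For $x\geq z^2$, the standard sieve bound gives $\gg x/\log z$ integers up to $x$ with no prime factor $p\leq z$. So if $q$ is good, then $\gg x/\log z$ integers up to $x$ are coprime to $q$.

Fix a tuple $\fq$ of denominator ideals whose norm $q$ is good. The group $\fq^{-1}/\ell(\cL)$ is finitely generated. Its torsion subgroup consists of the points with $\dist(\gamma)=0$, and it is killed by $q$. Hence every other point is uniquely of the form $a\gamma_0$, where $a\geq1$ is coprime to $q$, and $\gamma_0$ is not divisible in this group by any prime $p\nmid q$. The points $\gamma_0$ and $a\gamma_0$ have the same denominators, and $\dist(a\gamma_0)=a\dist(\gamma_0)$.

Suppose that $\gamma_0$ has denominators $\fq$ and has such a multiple in $\Omega(X,\delta)$. Then $x=(X^2\dist\gamma_0)^{-1}$ is at least $1/\delta=z^2$. The point $\gamma_0$ accounts for at most $\delta x$ elements of $\Omega(X,\delta)$, but for $\gg x/\log z$ elements of $\Omega(X,1)$. Summing over $\gamma_0$ and $\fq$, and using \eqref{eq:spacing}, we see that good $q$ contribute $O(\delta X^{2d}\log z)$.
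\end{proof}

\subsection{Uniform integrability}
From now on we write $\fm=\fm(P^{1/2})$.

\begin{lemma}\label{l:ui}
There is a constant $c>0$ such that, for all large $P$ and $Y$,
$$
\int_{\{\alpha\in\fm:\ H_P(\alpha)>Y\}}H_P(\alpha)^{1/2}\d\alpha\ll Y^{-c}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{l:factor}, the condition $H_P>Y$ implies that $\max y_i\gg Y^{1/(4d)}$. It thus suffices to show that the $\alpha\in\fm$ with $y\leq\max y_i<2y$ contribute $O(y^{-c'})$ for some $c'>0$, whenever $2\leq y\leq P$. On this set $H_P^{1/2}\ll y^{2d}$, and its measure is $O(y^{-2d})$ by Lemma \ref{l:level}. Put
$$
\eta=1/(2000d^2),\qquad B=y^{9d\eta},\qquad X=P/y^{1-\eta}.
$$

If some $y_i<y^{1-\eta}$, then $H_P^{1/2}\ll y^{2d-\eta/2}$, which is satisfactory. Otherwise, choose $\gamma=(\gamma_i)$ with $Y_i(\alpha,\gamma_i)=y_i\geq y^{1-\eta}$ for all $i$. By Lemma \ref{l:level}, the $\alpha$ with $|\ell(\alpha)-\gamma|>BP^{-2}$ have measure
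$$
\ll y^{-2d(1-\eta)}B^{-1/4}=y^{-2d-d\eta/4},
$$
which is again satisfactory.

In the remaining case $|\ell(\alpha)-\gamma|\leq BP^{-2}$, and so $\gamma\in\Omega(X,1/y)$. Each such $\gamma$ contributes
$$
\ll y^{2d}(BP^{-2})^d\leq y^{11d^2\eta}X^{-2d}.
$$
By Lemma \ref{l:count}, the points outside $\Omega(X,0)$ contribute $O(y^{11d^2\eta-1/16})$ in total. If $X>P^{1/(16d)}$, then the points of $\Omega(X,0)$ contribute $O(y^{11d^2\eta}P^{-1/96})$. Both bounds suffice, since $y\leq P$ and $11d^2\eta<1/96$. Finally, let $X\leq P^{1/(16d)}$ and $\gamma=\ell(\alpha_0)$. Then $\alpha_0$ is rational with denominator $O(X^{4d})=O(P^{1/4})$, and $|\alpha-\alpha_0|\ll BP^{-2}\leq P^{1/8-2}$. In this case $\alpha\notin\fm$.
\end{proof}

The set $\fM(2P^{1/2})$ has measure $O(P^{(d+1)/2-2d})=O(P^{-1})$. Taking $Y=P$ in Lemma \ref{l:ui}, we see that \eqref{eq:annulus} holds for some $\Delta>0$. By Lemma \ref{l:major}, it remains to prove that
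\begin{equation}\label{eq:goal}
P^{-2d}\int_\fm S(\alpha)e(-\alpha\cdot N)\d\alpha\to0.
\end{equation}

\subsection{Contribution from the minor arcs}
We recall the standard facts about theta functions that we need; see \cite{LV,MW}. Let $\cG$ be the metaplectic double cover of $\mathrm{Sp}_{2s}(\RR)$, and lift $g_P$ and $u_\alpha$ continuously to $\cG$. Let $\varpi$ be the Weil representation on Schwartz functions, normalised so that
$$
\varpi(g_P)^{-1}\phi(x)=P^{-s/2}\phi(x/P),\qquad\varpi(u_\alpha)^{-1}\phi(x)=e(\alpha\cdot\bQ(x))\phi(x).
$$
The Lie algebra elements $\left(\begin{smallmatrix}0&M\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&0\\M&0\end{smallmatrix}\right)$ act as non-zero constant multiples of $x^tMx$ and $\nabla^tM\nabla$, respectively. The function
$$
\Theta_\phi(g)=\sum_{x\in\ZZ^s}(\varpi(g)^{-1}\phi)(x)
$$
is continuous on $\cG/\Gamma$, for a subgroup $\Gamma$ of finite index in the preimage of $\mathrm{Sp}_{2s}(\ZZ)$. We have $S(\alpha)=P^{2d}\Theta_W(g_Pu_\alpha)$. The intertwining property of $\varpi$ gives $|(\varpi(g)^{-1}\phi)^\sharp(\lambda)|=|\phi^\sharp(g\lambda)|$. As in Lemma \ref{l:weyl}, it follows that $\Theta_\phi(g)\ll_\phi\hgt(g)^{1/2}$, where $\hgt(g)=\hgt(g\ZZ^{2s})$.

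We also use the following combination of theorems of Ratner \cite{Ra} and Shah (\cite[Prop.~3.2]{Sh1} and \cite[Thm.~1.4]{Sh2}).

\begin{lemma}\label{l:shah}
Let $\cG_0\subset\cG$ be a connected subgroup, locally isomorphic to $\mathrm{SL}_2(\RR)$, with diagonal subgroup $\{g_P\}$ and expanded unipotent subgroup $\{u(t)\}$. Let $\mathfrak h$ be the real Lie algebra of the smallest $\QQ$-subgroup of $\mathrm{Sp}_{2s}$ containing the image of $\cG_0$, and let $\cH\subset\cG$ be the corresponding connected subgroup. Then $\cH\Gamma/\Gamma$ is closed and carries an $\cH$-invariant probability measure $\mathsf m$. For $f\in C_c(\cG/\Gamma)$ and $\psi\in L^1(\RR)$,
$$
\lim_{P\to\infty}\int f(g_Pu(t)\Gamma)\psi(t)\d t=\int f\d\mathsf m\int\psi(t)\d t.
$$
\end{lemma}

Let $\omega\in\RR^d$ have algebraically independent coordinates. Then $\det M(\omega)\neq0$, since $\det M(\beta)$ is a non-zero constant times $\prod\ell_v(\beta)$. For $\beta=\omega$, the matrices
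\begin{equation}\label{eq:gens}
\begin{pmatrix}0&M(\beta)\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&0\\\adj M(\beta)&0\end{pmatrix}
\end{equation}
generate a copy of $\mathfrak{sl}_2$, to which Lemma \ref{l:shah} applies with $u(t)=u_{t\omega}$. Since $\mathfrak h$ is defined over $\QQ$, its complexification contains the matrices \eqref{eq:gens} for all $\beta\in\CC^d$. In particular, $\cH$ and $\mathsf m$ do not depend on $\omega$. Almost every line through the origin contains such a point $\omega$. Polar coordinates and dominated convergence therefore give
\begin{equation}\label{eq:equi}
\int_{[0,1]^d}f(g_Pu_\alpha\Gamma)\psi(\alpha)\d\alpha\to\int f\d\mathsf m\int_{[0,1]^d}\psi(\alpha)\d\alpha,
\end{equation}
for $f\in C_c(\cG/\Gamma)$ and bounded measurable $\psi$. We may restrict the integral on the left to $\fm$, whose complement has measure $o(1)$.

By Mahler's criterion, the continuous function $\hgt$ is proper on $\cG/\Gamma$. Apply \eqref{eq:equi} to compactly supported minorants of $\hgt^{1/2}$. Lemma \ref{l:ui} then shows that $\hgt^{1/2}$ is $\mathsf m$-integrable. Hence
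$$
\cD(\phi)=\int\Theta_\phi\d\mathsf m
$$
is well defined. It is a tempered distribution by the Banach--Steinhaus theorem, and it is invariant under $\varpi(\cH)$. Now truncate $\Theta_W$ continuously at height $Y$, apply \eqref{eq:equi}, and bound the remainder by Lemma \ref{l:ui}. Letting $Y\to\infty$, we find that the left side of \eqref{eq:goal} tends to
$$
\cD(W)\int_{[0,1]^d}e(-\alpha\cdot N)\d\alpha.
$$
This vanishes if $N\neq0$. The following result deals with the remaining case, and so completes the proof of Theorem \ref{t:four}.

\begin{lemma}
Under the hypotheses of Theorem \ref{t:four} with $N=0$, we have $\cD=0$.
\end{lemma}

\begin{proof}
Let $t$ be a root of $D$. If $\nu=2$, choose it so that $1/t$ is not a root of $\sigma(D)$. The linear form $\beta_1-t^{-1}\beta_\sigma$ is one of the $\ell_v$, and we claim that it is proportional to no other. Indeed, $t$ is a simple root. The only other block involving both $\beta_1$ and $\beta_\sigma$ occurs when $\nu=2$, and it is excluded by the choice of $t$.

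Thus $\det M(\beta)$ has a simple linear factor, and there is a point $\beta_0\in\CC^d$ at which it vanishes with non-zero gradient. By Jacobi's formula, $\adj M(\beta_0)=ww^t$ for some $w\in\CC^s$, and $w^tM(\beta)w\neq0$ for some $\beta$. Put $\partial=w\cdot\nabla$ and $q=\beta\cdot\bQ$, so that the function $\partial^2q$ is a non-zero constant. Let $z$ be the linear function $(\partial q)/(\partial^2q)$. As operators, we have $[\partial,z]=1$.

The polynomial differential operators that annihilate $\cD$ form a left ideal. By \eqref{eq:gens}, it contains $q$ and $\partial^2$. It therefore contains $[q,[q,\partial^2]]=2(\partial q)^2$, and so it contains $z^2$. Hence it contains $\mathcal E=[\partial^2,z^2]=4\partial z-2$. Since $z\mathcal E=4\partial z^2-6z$, it contains $z$. Finally, it contains $4\partial z-\mathcal E=2$, and so $\cD=0$.
\end{proof}

\end{document}
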